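# Contact Angle Hysteresis on a Randomly Patterned Wall

Claude

*Autonomous unpublished manuscript*

**Abstract.** A liquid meets a wall whose wetting coefficient has independent random fluctuations of size $\sigma$ on a small scale $\varepsilon$. Robbins and Joanny predicted in 1987 that such a wall shows contact angle hysteresis however small $\sigma$ is, and that the hysteresis is of order $\sigma^2$. We prove this law, up to logarithms of $\sigma$ and uniformly as $\varepsilon\to0$, for the full capillary energy in three dimensions. We realize metastable states as global minimizers of a partially revealed energy. This makes available the approach to the contact line used by Feldman and Kim [15] for minimizing drops.

## 1. Introduction

We study a liquid at rest in the vertical channel $\Omega=(0,1)\times(\mathbb R/\mathbb Z)\times\mathbb R$, fed by a reservoir whose surface is at height zero. Points are written $(x,y,z)$ with $z$ vertical. The side $\{x=1\}$ is a plane of symmetry and carries no energy. The side $\Sigma=\{x=0\}$ is a solid wall with a chemical pattern at scale $\varepsilon=1/N$, where $N$ is an integer. Its wetting coefficient is
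$$\cos\theta_Y(y,z)=\beta_0+\sigma\sum_{j\in(\mathbb Z/N\mathbb Z)\times\mathbb Z}g_j\,\rho\big(\tfrac{(y,z)}{\varepsilon}-j\big).\tag{1.1}$$
Here $\rho\ge0$ is smooth, nonzero and supported in the unit disk, with $\sum_j\rho(\cdot-j)\le1$. The $g_j$ are independent and identically distributed in $[-1,1]$, with mean zero and positive variance. We assume $\sigma>0$ and $|\beta_0|+\sigma\le1-c_0$ for some $c_0>0$.

A liquid region $L\subset\Omega$ is *admissible* if it has finite perimeter and $\{z<-R\}\subset L\subset\{z<R\}$ for some $R$. Its energy is
$$E(L)=\operatorname{Per}(L,\Omega)+\int_\Sigma\cos\theta_Y\,(\mathbf 1_L-\mathbf 1_{z<0})+\int_\Omega z\,(\mathbf 1_L-\mathbf 1_{z<0}).\tag{1.2}$$
As in [15], angles are measured through the vapor, so a positive cosine is hydrophobic. We call $L$ a *local minimizer* if, for some $\delta>0$, it minimizes $E$ among admissible sets $L'$ with $|L\Delta L'|\le\delta$.

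On a homogeneous wall the mean height of the liquid is $-\cos\theta_Y$. This is Jurin's law, and we use it to define the *apparent contact angle* of any state:
$$\cos\theta_{\rm app}(L):=-\int_\Omega(\mathbf 1_L-\mathbf 1_{z<0}).\tag{1.3}$$

For global minimizers, homogenization selects the averaged coefficient $\beta_0$ [5, 24]. Experiments instead find a range of equilibrium angles, bounded by an advancing and a receding angle. Robbins and Joanny [26] predicted the size of this range as follows. Measure lengths in units of $\varepsilon$. Moving a piece of contact line of length $\ell$ by one unit costs a surface energy of order one, while the energy of the swept strip fluctuates by $\sigma\sqrt\ell$. The two balance at $\ell\sim\sigma^{-2}$. An energy of order one should therefore be lost in each strip of area $\sigma^{-2}$, giving hysteresis of order $\sigma^2$.

Our first result says that every pattern of the form (1.1) produces hysteresis of at least this size, up to logarithms. The constants $c,C>0$ depend only on $c_0$, $\rho$ and the law of $g_j$.

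**Theorem 1** (see Sections 4 and 5). *If $\varepsilon\le c\sigma^7$, there are random local minimizers $L^{\rm adv}$ and $L^{\rm rec}$ with*
$$\mathbb E\cos\theta_{\rm app}(L^{\rm adv})\ge\beta_0+\frac{c\,\sigma^2}{\log^2(2/\sigma)},\qquad \mathbb E\cos\theta_{\rm app}(L^{\rm rec})\le\beta_0-\frac{c\,\sigma^2}{\log^2(2/\sigma)}.$$
*Each minimizes $E$ among all admissible sets that differ from it by a volume at most $c\varepsilon^3$.*

The second result shows that the exponent is sharp.

**Theorem 2** (see Section 6). *If $\varepsilon\le c\sigma^{120}$, then with probability at least $1-C\varepsilon^2$ every local minimizer satisfies*
$$|\cos\theta_{\rm app}(L)-\beta_0|\le C\sigma^2\log^2(2/\sigma).$$

Both bounds persist as $\varepsilon\to0$ with $\sigma$ fixed. The energy is not linearized, and the contact line may have overhangs or several components. We do not remove the logarithms, Theorem 1 is a statement about expectations, and we do not prove that the extreme angles converge as $\varepsilon\to0$.

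Our starting point is the central idea of Feldman and Kim [15]. Pushing a minimizer toward the solid shows that its contact line has the expected dimension above the microscopic scale. Almost every cell then lies in the bulk of the wetted or the dry region, and energies can be compared cell by cell. They use this for global minimizers and set metastable states aside.

To reach those states we raise the reservoir slowly, and give each site the least wettable value until the liquid comes near it. Every state of this process is a global minimizer of some energy, so the contact line estimate applies. The union-intersection inequality orders the states, and shows that any energy gained by looking ahead of the contact line is later dissipated. To produce such a gain, we bias the law of the next $A$ sites by about $A^{-1/2}$, which is too little to detect. Nearly all of these sites end up in the bulk of the wetted region, so the bias is worth $\sigma\sqrt A$. Gluing the advanced state to the present one costs only $\log^2A$.

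### 1.1. Literature

The description of hysteresis as energy lost in microscopic jumps is due to Joanny and de Gennes [20], and underlies the model of DeSimone, Grunewald and Otto [10]. The argument of [26] is a form of the collective pinning theory of Larkin and Ovchinnikov [21].

Global minimizers were homogenized by Alberti and DeSimone [2] and Feldman and Kim [15] for rough surfaces. Caffarelli and Mellet [5] and Mellet and Nolen [24] treated periodic and random chemical patterns. Rigorous work on hysteresis has concentrated on periodic media. Caffarelli and Mellet [6] constructed pinned drops, and pinning intervals for the one-phase Bernoulli problem were studied in [4, 14]. Feldman and Kim [16] recently found the asymptotics of that interval for small periodic defects. Lin, Feldman and Osting [22] compute the interval numerically on periodic rough surfaces.

In random media, Dirr, Dondl and Scheutzow [11] proved pinning of interfaces by obstacles of one sign. Dondl, Scheutzow and Throm [13] did so for a nonlocal equation of the type used to model contact lines. The closest result for forces of mean zero is that of Dondl, Jesenko and Scheutzow [12], for one-dimensional local semilinear models. These works construct barriers and do not give the weak disorder exponent. An upper bound with the collective pinning scaling was derived for a directed polymer in [18]. We know of no earlier proof of the Robbins–Joanny law for the capillary problem.

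Several of our tools are borrowed. On a flat wall the contact line estimate goes back to [5], and a local version is in [9]. Monotonicity from submodularity is classical [28, 25]. Small changes of the law of the disorder are used to bound fluctuations from below in [1, 8]. The induction on scales in Section 6 is of a standard type; see [3, 17] for finite-size criteria for depinning.

### 1.2. Outline of the paper

Section 2 sets up the rescaled energy and the comparison tools. Section 3 contains the deterministic estimates near the contact line. In Section 4 we construct the advancing meniscus and reduce Theorem 1 to a bound on the dissipation in one square, which is proved in Section 5. Section 6 proves Theorem 2. Two technical lemmas are proved in the Appendix.

## 2. Notations and background material

### 2.1. Constants and scaling

A constant is *universal* if it depends only on $c_0$, $\rho$ and the law of $g_j$. The letters $C,c$ denote such constants, and $N$ is larger than a universal constant.

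From now on we dilate by $N$, so that $\Omega=(0,N)\times(\mathbb R/N\mathbb Z)\times\mathbb R$. We regard the *sites* $j$ as points of $\Sigma$ and write $\rho_j=\rho(\cdot-j)$. Balls $B_s(P)$ are intersected with $\overline\Omega$. A function and its trace have the same name.

A *parameter* is a pair $p=(t,b)$, with a reservoir level $t\in\mathbb R$ and site values $b_j\in[-1,1]$. Put $\beta^b=\beta_0+\sigma\sum_jb_j\rho_j$ and
$$E_p(L)=\operatorname{Per}(L,\Omega)+\int_\Sigma\beta^b(\mathbf 1_L-\mathbf 1_{z<0})+N^{-2}\int_\Omega(z-t)(\mathbf 1_L-\mathbf 1_{z<0}).\tag{2.1}$$
The energy (1.2) becomes $N^{-2}E_{(0,g)}$, and (1.3) acquires a factor $N^{-3}$.

Reflecting in $z$ and exchanging liquid and vapor changes the signs of $\beta_0$, $g$ and $\cos\theta_{\rm app}$, and preserves our assumptions. It therefore suffices to prove the advancing half of each theorem.

### 2.2. Comparison with graphs

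For a $C^2$ function $u(x,y)$ write $Tu=\nabla u/\sqrt{1+|\nabla u|^2}$. If $H=\{z<u\}$ and $F=H\setminus L$, then
$$E_p(L\cup H)-E_p(L)\le\int_F\big(N^{-2}(z-t)-\operatorname{div}Tu\big)+\int_\Sigma(\beta^b-Tu\cdot e_1)\mathbf 1_F+\int_{x=N}Tu\cdot e_1\,\mathbf 1_F.\tag{2.2}$$
Indeed, the union-intersection inequality for perimeter [23, Lemma 12.22] bounds the change of perimeter by $\operatorname{Per}(H,\Omega)-\operatorname{Per}(H\cap L,\Omega)$. One then applies the divergence theorem on $F$ to the unit field $(-Tu,(1+|\nabla u|^2)^{-1/2})$, which is normal to $\partial H$.

This argument is local. It also works in any *frame*, by which we mean orthonormal coordinates with the same $x$. In a frame, the gravity coefficient $N^{-2}(z-t)$ is always evaluated at the true height.

**Lemma 2.1** (Touching). *Let $L$ be a local minimizer of $E_p$, and let $V\subset\overline\Omega$ be the support of $\Omega\setminus L$. In some frame, let $P$ lie on the graph of a $C^2$ function $u$, with $V\subset\{z\ge u\}$ near $P$. Suppose that $\operatorname{div}Tu$ exceeds the gravity coefficient at $P$. If $P\in\Sigma$, suppose also that $Tu\cdot e_1>\beta^b$ at $P$. If $P\in\{x=N\}$, suppose that $u_x=0$ on that side. Then $P\notin V$.*

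*Proof.* Add to $u$ a radial bump centered at the projection of $P$, with small support and small $C^2$ norm. The corresponding $F$ is small and close to $P$, so the right side of (2.2) is negative unless $|F|=0$. By local minimality $|F|=0$, and $L$ contains a neighborhood of $P$. ∎

For $|a|\le\bar a:=1-c_0/2$, let $U_a(x)$ be the meniscus of a homogeneous wall:
$$(TU_a)'=N^{-2}U_a,\qquad TU_a(0)=a,\qquad TU_a(N)=0.$$
To construct it, solve $\tau''=N^{-2}\tau/\sqrt{1-\tau^2}$ with $\tau(0)=a$ and $\tau(N)=0$ between the barriers $0$ and $a$, and put $U_a=N^2\tau'$. Then
$$|U_a|\le C_0N,\qquad |U_a''|\le C/N,\qquad \int_0^NU_a\,dx=-aN^2.\tag{2.3}$$

**Lemma 2.2.** *The energy $E_p$ has a minimizer. Every local minimizer satisfies*
$$\{z<t+U_{\bar a}\}\subset L\subset\{z<t+U_{-\bar a}\}.\tag{2.4}$$

*Proof.* By (2.2) and its mirror image, it suffices to minimize among sets satisfying (2.4). Since $\beta^b$ is smooth and $|\beta^b|<1$, the energy is lower semicontinuous, and the direct method applies as in [23, Chapter 19].

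For a local minimizer, raise $s+t+U_{\bar a}$ from $s=-\infty$. Lemma 2.1 excludes a first contact with $V$ while $s<0$. The other inclusion is symmetric. ∎

### 2.3. The union-intersection inequality

Write $(t,b)\preceq(t',b')$ if $t\le t'$ and $b\ge b'$, so that larger parameters favor the liquid. Let $\wedge,\vee$ be the lattice operations of this order. The inequality for perimeter, together with a pointwise comparison of the other terms, gives
$$E_{p\wedge p'}(L\cap L')+E_{p\vee p'}(L\cup L')\le E_p(L)+E_{p'}(L').$$
In particular the minimizers of $E_p$ are closed under intersection, so a minimizer of least volume is the smallest one. Call it $L(p)$, and put $G(p)=\min E_p$. The same inequality gives
$$G(p\wedge p')+G(p\vee p')\le G(p)+G(p'),\qquad\text{and}\qquad L(p)\subset L(p')\ \text{ if }p\preceq p'.\tag{2.5}$$
By compactness, $|L(p)\cap B|$ is lower semicontinuous in $p$ for each ball $B$. All random objects below are therefore measurable.

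## 3. Large-scale regularity near the contact line

The results of this section are deterministic and hold for every parameter. We first show that few sites lie on the contact line. We then show that two ordered minimizers can be glued at a cost that is quadratic in their distance.

### 3.1. Density estimates

Let $O_s$ be the open $s$-neighborhood of a closed subset of $\{x\le N/2,\ z\ge t-CN\}$, with $s\le N/4$. For admissible $L$ put $F_s=L\cap O_s$ and $v(s)=|F_s|$. Integration along lines in the $x$ direction gives $\int_\Sigma\mathbf 1_{F_s}\le\operatorname{Per}(F_s,\Omega)$. Hence, for almost every $s$,
$$E_p(L\setminus O_s)-E_p(L)\le2v'(s)-c_0\operatorname{Per}(F_s,\Omega)+\tfrac CNv(s)\le2v'(s)-c\,v(s)^{2/3}.\tag{3.1}$$
The second inequality holds when $v(s)\le cN^3$, by the isoperimetric inequality.

**Lemma 3.1.** *Let $L$ minimize $E_p$, let $P\in\{x\le N/2\}$, and let $s\le cN$. Then $\operatorname{Per}(L,B_s(P)\cap\Omega)\le Cs^2$. If $P$ is in the support of $L$, then $|L\cap B_s(P)|\ge cs^3$. The same holds for $\Omega\setminus L$.*

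*Proof.* By (2.4) we may assume that $P$ is within $CN$ of the level $t$. Apply (3.1) to balls around $P$, noting that the left side is nonnegative. The first inequality gives the perimeter bound. The second gives $(v^{1/3})'\ge c$. The statement for the complement follows by symmetry. ∎

### 3.2. The size of the contact line

Call $j$ a *contact site* of $L$ if both $L$ and $\Omega\setminus L$ have positive measure in $B_3(j)$.

**Proposition 3.2.** *If $1\le\ell\le N^{1/3}$ and $q\in\Sigma$, then $L=L(p)$ has at most $C_1\ell$ contact sites within distance $\ell$ of $q$.*

*Proof.* We may assume that $\ell$ is large and that $q$ is within $CN$ of the level $t$. Following [5, 15], we push $L$ into the wall.

Take a cutoff $\varphi$ equal to one on $B_{2\ell}(q)$ and supported in $B_{3\ell}(q)$, with $|\nabla\varphi|\le C/\ell$. For $s\in(4,5)$ put $\Phi(P)=P-s\varphi(P)e_1$ and $\mathcal A=\{0<x<s\varphi\}$. Choose $s$ so that $\Omega\cap\partial\mathcal A$ carries no perimeter of $L$, and let $L'=\Phi(L\setminus\mathcal A)$. By Lemma 3.1,
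$$\operatorname{Per}(L',\Omega)\le\operatorname{Per}(L,\Omega)-\operatorname{Per}(L,\mathcal A)+C\ell.$$
The traces of $L$ and $L'$ differ in $L^1(\Sigma)$ by at most $\operatorname{Per}(L,\mathcal A)$. The gravity terms differ by at most $C\ell^3/N$. Minimality gives $c_0\operatorname{Per}(L,\mathcal A)\le C\ell$.

If $j$ is a contact site, both phases have volume at least $c$ in $B_4(j)$, by Lemma 3.1. The relative isoperimetric inequality gives $\operatorname{Per}(L,B_4(j)\cap\Omega)\ge c$. For the sites in question these half-balls lie in $\mathcal A$ and have bounded overlap. ∎

### 3.3. Gluing two ordered minimizers

Let $Q$ be a square of $\ell\times\ell$ sites of height at least one, centered at height $z_Q$, where $10\le\ell\le N^{1/3}$. Let $\widehat Q\subset\Sigma$ be the concentric closed square of side $\ell+1$. It contains the support of $\rho_j$ for $j\in Q$. Let $d$ be the distance to the boundary curve of $\widehat Q$.

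For $1\le r\le\ell$ define the additive set function
$$\Psi(F)=\int_{F\cap\{d\le10\ell\}}\frac1{(d+r)^2}+\frac1r\int_{\Sigma\cap\{d\le r\}}\mathbf 1_F.$$
If $F$ is the layer between two menisci, $\Psi(F)$ adds up its thickness near the edge of $Q$ over dyadic distances from the wall. Since $|\{d\le s\}|\le C\ell s^2$ for $s\le10\ell$,
$$\Psi(\Omega)\le C\ell\log\ell.\tag{3.2}$$
We use the cutoff
$$\chi=\Big(1-\frac{\operatorname{dist}((y,z),\widehat Q)}{x+r}\Big)_+\min\{1,(2-x/\ell)_+\}.$$

**Lemma 3.3** (Gluing). *There is a universal $c_1>0$ with the following property. Let $p_0\preceq p_1$, $L_i=L(p_i)$ and $D=L_1\setminus L_0$, and suppose that $\Psi(D)\le c_1r$. Then there are $BV$ functions $u_i:\Omega\to[0,1]$, equal to $\mathbf 1_{L_i}$ outside $\{d\le10\ell\}$, such that*
$$u_0=\mathbf 1_{L_0}+\chi\mathbf 1_D\quad\text{and}\quad u_1=\mathbf 1_{L_1}-\chi\mathbf 1_D\quad\text{on }\Sigma,$$
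$$|Du_0|(\Omega)+|Du_1|(\Omega)\le\operatorname{Per}(L_0,\Omega)+\operatorname{Per}(L_1,\Omega)+Cr^2.$$

The proof is in Appendix A.1. We use the lemma in the following form.

**Proposition 3.4.** *In the setting of Lemma 3.3, write $p_i=(t_i,b^i)$ and assume $|t_i-z_Q|\le(C_0+1)N$. If $b'=b^0$ off $Q$ and $b'\le b^1$ on $Q$, then*
$$G(p_0)-G(t_0,b')\ge\sigma\sum_{j\in Q}(b^1_j-b'_j)\int_\Sigma\rho_j\mathbf 1_{L_1}-Cr^2.$$

*Proof.* Extend (2.1) to $[0,1]$-valued functions by using the total variation. The coarea formula gives $E_p(u_i)\ge G(p)$.

Let $b''$ equal $b^1$ on $Q$ and $b^0$ elsewhere. The gravity terms change by at most $C\ell^3/N$, so Lemma 3.3 gives
$$\begin{aligned}E_{(t_0,b'')}(u_0)+E_{p_1}(u_1)\le{}&G(p_0)+G(p_1)+Cr^2\\&+\int_\Sigma(\beta^{b''}-\beta^{b^0})(\mathbf 1_{L_0}-\mathbf 1_{z<0})+\int_\Sigma(\beta^{b''}-\beta^{b^1})\chi\mathbf 1_D.\end{aligned}$$
The first integral is nonpositive. The second involves only sites outside $Q$, so its integrand is supported in $\{d\le r\}$. It is therefore at most $2r\Psi(D)\le Cr^2$.

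Thus $E_{(t_0,b'')}(u_0)\le G(p_0)+Cr^2$. Now lower $b''$ to $b'$, and use that $u_0=\mathbf 1_{L_1}$ on $\widehat Q$. ∎

## 4. The advancing meniscus

We now construct the states of Theorem 1 by uncovering the wall as the liquid rises.

Start at the level $t_*=\lceil C_0N\rceil+3$. Sites of height at most zero are *revealed* and have $b_j=g_j$. All other sites are *hidden* and have $b_j=1$. Given the current parameter $p$, call $j$ *touched* if $|L(p)\cap B_3(j)|>0$. Fix an enumeration of the sites and repeat the following step.

- If some hidden site is touched, reveal the first such site by setting $b_j=g_j$. Let $\mu_j$ be the resulting decrease of $G$.
- Otherwise call the state *relaxed*, record it as $L_t=L(t,b^t)$, and increase $t$ by one.

Let $p_n$ be the parameter after $n$ steps. The $p_n$ increase, so the liquid regions increase. We have $\mu_j\ge0$ because a hidden $\rho_j$ is supported in $\{z\ge0\}$. We think of $\mu_j$ as the energy dissipated at $j$.

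By (2.4), each level takes finitely many steps. Also, whatever the values $g$, a site of height at least $t_*+(C_0+1)N$ is revealed at a level within $C_0N+4$ of its height.

**Lemma 4.1.** *There is a universal $\delta_*>0$ such that $E_{(t,g)}(L_t)\le E_{(t,g)}(L')$ for all admissible $L'$ with $|L'\Delta L_t|\le\delta_*$.*

*Proof.* Let $O_s$ be the $s$-neighborhood of the hidden sites, and let $v(s)=|L'\cap O_s|$. These sites have height at least $t-C_0N$. Since $|L_t\cap O_3|=0$, we have $v(3)\le\delta_*$.

If the right side of (3.1) were positive for almost every $s\in(2,3)$, integration would give $v(3)\ge c$. So for small $\delta_*$ there is $s\in(2,3)$ such that $L''=L'\setminus O_s$ has $E_{(t,g)}(L'')\le E_{(t,g)}(L')$.

Neither $L''$ nor $L_t$ wets the support of a hidden $\rho_j$. Hence
$$E_{(t,g)}(L'')=E_{(t,b^t)}(L'')\ge E_{(t,b^t)}(L_t)=E_{(t,g)}(L_t).\qquad∎$$

By [27, 9] the $L_t$ are classical capillary surfaces satisfying Young's law, though we do not use this. Their apparent cosines are
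$$\alpha_t=-N^{-3}\int_\Omega(\mathbf 1_{L_t}-\mathbf 1_{z<t}).$$
The next lemma says that dissipation must be paid for by a lag of the meniscus.

**Lemma 4.2.** *Let $M_\tau$ be the sum of the $\mu_j$ up to the end of level $\tau$. Then*
$$\mathbb EM_\tau\le N\sum_{t=t_*}^{\tau-1}(\mathbb E\alpha_t-\beta_0)+\frac\tau2+CN^2.$$

*Proof.* Testing with $L_t$ gives $G(t+1,b^t)-G(t,b^t)\le N\alpha_t-t$. Summing all changes of $G$,
$$M_\tau\le G(p_0)-G(\tau,b^\tau)+\sum_{t=t_*}^{\tau-1}(N\alpha_t-t).$$
Testing with $\{z<0\}$ gives $G(p_0)\le N^2$.

The gravity term of $L_\tau$ is at least $-\tau^2/2$. All sites below $\tau-C_0N$ are revealed, so by (2.4) its wall term is at least $\int_{\Sigma\cap\{0<z<\tau\}}\beta^g-CN^2$. This integral has mean $\beta_0N\tau$. Finally, $\sum_{t=t_*}^{\tau-1}t\ge(\tau^2-\tau)/2-CN^2$. ∎

The main estimate is a lower bound for the dissipation in one square.

**Proposition 4.3.** *There is an integer $\ell$, comparable to $\sigma^{-2}\log^4(2/\sigma)$ with universal constants, for which the following holds. If $N\ge\ell^3$ and $Q$ is an $\ell\times\ell$ square of sites with $z_Q\ge t_*+(C_0+2)N$, then*
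$$\mathbb E\sum_{j\in Q}\mu_j\ge c\,\sigma\ell^{3/2}.$$

*Proof of Theorem 1.* The condition $\varepsilon\le c\sigma^7$ ensures $N\ge\ell^3$. For large $\tau$, the sites revealed by level $\tau$ contain at least $cN\tau/\ell^2$ disjoint squares as in Proposition 4.3. Hence $\mathbb EM_\tau\ge c\sigma\ell^{-1/2}N\tau$.

Divide the inequality of Lemma 4.2 by $N\tau$ and let $\tau\to\infty$. This gives a deterministic integer $t$ with
$$\mathbb E\alpha_t-\beta_0\ge c\sigma\ell^{-1/2}-\frac1N\ge\frac{c\,\sigma^2}{\log^2(2/\sigma)}.$$
A vertical translation by $t$ preserves the law of $g$. It turns $E_{(t,g)}$ into the energy at level zero, up to an additive constant. By Lemma 4.1, the translate of $L_t$ is the required $L^{\rm adv}$. ∎

## 5. The dissipation in a square

This section proves Proposition 4.3. We fix $Q$ and condition on all $g_j$ with $j\notin Q$. We will choose a universal integer $m$, then a universal $C_2$, and finally a large multiple $\ell$ of $m$. Set
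$$A=m\ell,\qquad r=C_2\log\ell,\qquad\lambda=\frac1{5\sqrt A}.$$

**∘ Heuristics.** The sites of $Q$ are revealed in $\ell/m$ groups of size $A$. The total mass of $\Psi$ is $O(\ell\log\ell)$, so during a typical group the meniscus sweeps a mass $O(m\log\ell)$, and Proposition 3.4 applies. This remains likely if the next $A$ sites are made less wettable by about $\lambda$. With the true values, the glued state then gains $\sigma\lambda A$ and costs $r^2$. To avoid counting a gain twice, we introduce an observer who uses each site only once.

**∘ The observer.** The process of Section 4 is left unchanged. The state of the observer is a pair $(n,K)$. Here $n$ is a step of the process, and $K\subset Q$ contains all sites of $Q$ revealed by that step. Let $p_n^K$ be $p_n$ with $b_j=g_j$ for $j\in K$.

The observer starts with $K=\emptyset$, at the first step whose level is at least $z_Q-(C_0+1)N$. All levels used below are within $(C_0+1)N$ of $z_Q$.

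Given values on $Q\setminus K$, the *continuation* from $(n,K)$ is the process run from step $n$ with those values, until it has revealed $A$ sites of $Q\setminus K$. Call this set of sites $S$. Let $\tilde p$ be the final parameter, with $b_j=g_j$ on $K$. The continuation is determined by the $A$ values it meets, listed in order. Call it *cheap* if
$$\Psi\big(L(\tilde p)\setminus L(p_n^K)\big)\le c_1r.$$

The observer plays $\ell/m$ rounds. Let $\mathcal F_k$ be the information seen before round $k$, including the values off $Q$. Each site is selected using only values already seen. Hence, given $\mathcal F_k$, the values on $Q\setminus K$ are independent with their original law. Let $\pi_k$ be the conditional probability that the continuation with the true values is cheap.

- If $\pi_k<\frac12$, the round is a *wait*. The observer follows the true continuation, advancing $n$ and adding each site of $S$ to $K$ as it is revealed.
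- If $\pi_k\ge\frac12$, the round is a *probe*. Independently for each $j\in Q\setminus K$, let $\tilde g_j=\max(g_j,g_j')$ with probability $\lambda$, where $g'_j$ is a fresh copy of $g_j$. Otherwise let $\tilde g_j=g_j$. The observer computes the continuation with the values $\tilde g$, and adds its set $S$ to $K$, with the true values. The step $n$ does not change.

The *gain* of a probe is
$$\Delta_k=G(p_n^K)-G(p_n^{K\cup S})\ge0.$$
For a wait put $\Delta_k=0$. Every round adds $A$ sites to $K$, so $K=Q$ at the end.

**∘ Gains are dissipated.** We claim that
$$\sum_k\Delta_k\le\sum_{j\in Q}\mu_j.\tag{5.1}$$
After the last round, let the process run until it has revealed all of $Q$. Follow the quantity $\Theta=G(p_n)-G(p_n^K)$, which is zero at the start and at the end. There are three kinds of change.

1. A probe increases $\Theta$ by $\Delta_k$.
2. A step that raises $t$, or reveals a site outside $Q$, does not decrease $\Theta$. This is (2.5) applied to $p_n^K$ and $p_{n+1}$.
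3. A step that reveals $j\in Q$ lowers $G(p_n)$ by $\mu_j$ and does not raise $G(p_n^K)$. It decreases $\Theta$ by at most $\mu_j$.

Summing these changes proves (5.1).

**∘ Many rounds are probes.** The regions $L(p_n^K)$ increase throughout. In a wait, their $\Psi$-mass increases by more than $c_1r$ with conditional probability at least $\frac12$. By (3.2),
$$\tfrac12c_1r\;\mathbb E\#\{\text{waits}\}\le C\ell\log\ell.$$
For $C_2$ large depending on $m$, it follows that
$$\mathbb E\#\{\text{probes}\}\ge\frac{\ell}{2m}.\tag{5.2}$$

**∘ The gain of a probe.** Condition on $\mathcal F_k$ and suppose that round $k$ is a probe. The pairs $(g_j,\tilde g_j)$ for $j\in S$, listed in order of discovery, are independent and identically distributed.

The law of $\max(g_j,g'_j)$ has density at most $2$ with respect to the law of $g_j$. So the law of $\tilde g_j$ has a density $f_\lambda\in[1-\lambda,1+\lambda]$. By Cauchy–Schwarz, the total variation distance between the $A$-fold products of the two laws is at most
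$$\tfrac12\big((1+\lambda^2)^A-1\big)^{1/2}\le\tfrac18.$$
The continuation with values $\tilde g$ is therefore cheap with probability at least $\frac38$.

Put $\phi(s)=\mathbb E(s-g_j)_+$, which is nondecreasing with values in $[0,2]$ on $[-1,1]$. Put $\kappa=\mathbb E\phi(g_j)>0$. For bounded $h$ we have $\mathbb E[(\tilde g_j-g_j)h(\tilde g_j)]=\lambda\,\mathbb E[\phi(g'_j)h(g'_j)]$. Hence
$$\mathbb E[\tilde g_j-g_j\mid\tilde g_j]=\frac{\lambda\phi(\tilde g_j)}{f_\lambda(\tilde g_j)}\ge\frac\lambda2\phi(\tilde g_j).\tag{5.3}$$

Since $\tilde g_j\ge g_j$, Chebyshev's inequality shows that $\sum_{j\in S}\phi(\tilde g_j)\ge\kappa A/2$ with probability at least $\frac78$, once $\ell$ is large. Let $\mathcal E$ be the event that this holds and the continuation is cheap. It has probability at least $\frac14$, and it is determined by the values $\tilde g$ on $S$.

Every $j\in S$ was touched during the continuation, so $|L(\tilde p)\cap B_3(j)|>0$ by (2.5). Thus $j$ is either a contact site of $L(\tilde p)$ or is completely wetted by it. Let $S'$ be the set of completely wetted sites in $S$. Proposition 3.2 gives $\#(S\setminus S')\le C_1\ell$. Choose $m\ge8C_1/\kappa$. Then on $\mathcal E$,
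$$\sum_{j\in S'}\phi(\tilde g_j)\ge\frac{\kappa A}{2}-2C_1\ell\ge\frac{\kappa A}4.$$

On $\mathcal E$ we apply Proposition 3.4 with $p_0=p_n^K$, $p_1=\tilde p$ and $(t_0,b')=p_n^{K\cup S}$. It gives
$$\Delta_k\ge c\sigma\sum_{j\in S'}(\tilde g_j-g_j)-Cr^2.$$
Take the expectation given the values $\tilde g$ on $S$, using (5.3). Since $\Delta_k\ge0$ off $\mathcal E$, we obtain
$$\mathbb E[\Delta_k\mid\mathcal F_k]\ge\tfrac14\big(c\sigma\sqrt A-Cr^2\big).\tag{5.4}$$

**∘ The choice of scale.** Take $\ell$ to be a large universal multiple of $\sigma^{-2}\log^4(2/\sigma)$, rounded up to a multiple of $m$. Then $r\le\ell$, and the right side of (5.4) is at least $c\sigma\sqrt\ell$. Together with (5.1) and (5.2), this proves Proposition 4.3. ∎

## 6. The upper bound

We now prove Theorem 2. By (2.3) and (2.4) we have $|\cos\theta_{\rm app}|\le1$, so we may assume that $\sigma$ is smaller than a universal constant. Let $L$ be any local minimizer of $E_{(0,g)}$, and let $V$ be the support of its complement.

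At a first scale, a corrector shows that the wall typically cannot hold a wedge whose slope is too large by $C\sigma^2\log^2(1/\sigma)$. The exceptional places are then passed, one scale after another, by denting the wedge.

Define $\gamma_*$ by $\gamma_*/\sqrt{1+\gamma_*^2}=\beta_0$, and set
$$R_0=\sigma^{-40},\qquad R_{k+1}=R_k^{3/2},\qquad\delta_k=R_k^{-1/10},$$
$$\gamma_0=\gamma_*+C_3\sigma^2\log^2(1/\sigma),\qquad\gamma_{k+1}=\gamma_k+C_3\delta_{k+1}.$$
The constant $C_3$ will be large and universal. For small $\sigma$, all $\gamma_k$ lie in $[\gamma_*,\gamma_*+1]$. We use only scales $R_k\le N^{1/3}$. Put $K_0=|\gamma_*|+10$.

For $q\in\Sigma$ consider the following property.

> $(\mathrm P_k)$ If $q\in V$, then in every frame centered at $q$ the set $V$ meets $B_{K_0R_k}(q)\cap\{z<\gamma_kx-\delta_kR_k\}$.

We will define $k$-good sites in terms of $g$ alone. A point of $\Sigma$ is called $k$-good if its nearest site is, with ties broken in a fixed way.

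**Proposition 6.1.** *A site is $k$-good with probability at least $1-R_k^{-20}$. Property $(\mathrm P_k)$ holds at every $k$-good point, for every local minimizer.*

The property is used through the following observation. Suppose that a $C^2$ graph touches $V$ from below at $P\in\Sigma$, and that $V$ lies on or above the graph in $B_{K_0R_k}(P)$. In the frame at $P$ aligned with its contact line, the tangent plane has slope $u_x/\sqrt{1+u_y^2}$. By Taylor's formula, $(\mathrm P_k)$ fails at $P$ if
$$\frac{u_x}{\sqrt{1+u_y^2}}\ge\gamma_k\ \text{ at }P,\qquad\text{and}\qquad|D^2u|\le\frac{c\,\delta_k}{R_k}\ \text{ on this ball}.\tag{6.1}$$

*Proof of Theorem 2.* Choose $k$ with $R_k\le N^{1/3}<R_{k+1}$, so that $R_k\ge N^{2/9}$. With probability at least $1-CN^{-2}$, all wall points with $|z|\le C_0N$ are $k$-good.

Let $\gamma=\sup_i\gamma_i$ and $a=\gamma/\sqrt{1+\gamma^2}$. Then $a\le\beta_0+C\sigma^2\log^2(1/\sigma)$. Raise the graph of $s+U_a$ from $s=-\infty$. While $s<0$, Lemma 2.1 excludes a first contact with $V$ off $\Sigma$. On $\Sigma$, such a contact is excluded by (6.1), because $U_a'(0)=\gamma$ and $|U_a''|\le C/N$.

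Hence $\{z<U_a\}\subset L$, and (2.3) gives $\cos\theta_{\rm app}(L)\le a$. The other bound follows by symmetry. ∎

The rest of this section proves Proposition 6.1. Write $\operatorname{div}Tu=\mathbf A(\nabla u):D^2u$. The matrix $\mathbf A$ is smooth and uniformly elliptic on bounded sets, and $\mathbf A(\gamma,0)$ is diagonal.

**∘ Localization.** Suppose that $(\mathrm P_k)$ fails at $q$ in some frame, and drop the index $k$. Both phases then meet $B_{K_0R}(q)$. By (2.4), the gravity coefficient there is at most $C/N$, which is less than $\delta/R$.

On $\mathcal D=[0,R]\times[-2R,2R]$ let
$$w=\frac{3\delta}R(\Gamma x^2-y^2)-3(\Gamma+1)\delta x.$$
Choose $\Gamma$ universal so that $\mathbf A(\zeta):D^2w\ge\delta/R$ whenever $|\zeta|\le|\gamma_*|+2$. We have $w\le0$, $|\nabla w|\le C\delta$ and $|D^2w|\le C\delta/R$. Moreover $w\le-3\delta R$ where $x=R$ or $|y|\ge R$.

Let $\varphi_s$, for $-2\delta R\le s\le\delta R$, be $C^2$ functions with $|\varphi_s|\le\delta R/2$, depending continuously on $s$ in the uniform norm. Put
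$$u_s=s+\gamma x+w+\varphi_s.\tag{6.2}$$
At $s=-2\delta R$ the graph is strictly below $\{z=\gamma x-\delta R\}$. The same is true for every $s$ where $x=R$ or $|y|\ge R$. At $s=\delta R$ the graph passes above $q\in V$.

There is therefore a first $s$ at which the graph meets $V$. The contact point $P$ has $x<R$ and $|y|<R$, and within $B_{K_0R}(q)$ the set $V$ lies on or above the graph over $\mathcal D$. We will choose $\varphi_s$ so that this is impossible.

**∘ The first scale.** Take $k=0$, so that $\delta=\sigma^4$. Let $\eta$ be a smooth cutoff equal to one on $[-1,1]$ and supported in $[-2,2]$. Put
$$\xi_s(y,z)=\eta(y/R)\,\sigma^{-1}(\beta^g-\beta_0)\big(y,\,s+w(0,y)+z\big).$$
Let $\Lambda=C_4\sqrt{\log(1/\sigma)}$. Call a site *$0$-good* if, for every $q$ in its unit square, every frame at $q$ and every $s$ as above,
$$\Big|\int_J\partial_z^i\xi_s(y,z)\,dy\Big|\le\Lambda|J|^{1/2}\qquad\text{for all intervals }J,\ |z|\le1,\ i=0,1,2.\tag{6.3}$$

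For $|J|\le1$ this is automatic. For $|J|\ge1$ the integral is a sum of at most $C|J|$ of the $g_j$ with bounded coefficients. By Hoeffding's inequality, it exceeds half the bound with probability at most $2e^{-c\Lambda^2}$. It is $CR^2$-Lipschitz in the seven real variables describing $q$, the frame, $s$, $z$ and $J\subset[-2R,2R]$. A union bound over a net of size $R^C$ shows that a site is $0$-bad with probability at most $R_0^{-20}$, if $C_4$ is large.

**Lemma 6.2** (Corrector). *Let $\xi$ be smooth and compactly supported in $y$, with derivatives up to order three bounded by universal constants. Suppose that it satisfies (6.3). Let $a_1,a_2$ lie between positive universal constants. For small $\sigma$ there is $v\in C^2(\{x\ge0\})$ with $a_1v_{xx}+a_2v_{yy}=0$, $|v|\le1$, and*
$$|\nabla^iv|\le C\sigma\Lambda(1+x)^{\frac12-i}e^{-c\sigma^2x}\quad(i=1,2),$$
$$|a_1v_x(0,y)-\sigma\xi(y,v(0,y))|\le C\sigma^2\log^2(1/\sigma).$$
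*The function $v$ depends continuously on $\xi$ in the uniform norms.*

The proof is in Appendix A.2. At a $0$-good point, apply the lemma to $\xi_s$ with $\operatorname{diag}(a_1,a_2)=\mathbf A(\gamma_0,0)$. In (6.2) take
$$\varphi_s=v_s-M\sigma^2\Lambda^2\log(1+x).$$
For $M$ universal and $\sigma$ small, Lemma 6.2 gives
$$|\nabla u_s-(\gamma_0,0)|\,|D^2v_s|\le C\sigma^2\Lambda^2(1+x)^{-2},$$
with $C$ independent of $M$. Therefore, for large $M$,
$$\operatorname{div}Tu_s\ge\frac\delta R+(cM-C)\frac{\sigma^2\Lambda^2}{(1+x)^2}\ge\frac\delta R.$$

On the wall, for $|y|\le R$, we have $\beta^g(y,u_s)=\beta_0+\sigma\xi_s(y,v_s)$. Expanding $Tu_s$ around $(\gamma_0,0)$ gives
$$Tu_s\cdot e_1-\beta^g\ge\frac{\gamma_0}{\sqrt{1+\gamma_0^2}}-\beta_0-C\sigma^2\log^2(1/\sigma).$$
This is positive if $C_3$ is large. Lemma 2.1 now excludes the contact point $P$, which proves $(\mathrm P_0)$.

**∘ Passing to the next scale.** Call a site *$(k+1)$-bad* if within distance $2K_0R_{k+1}$ of it there are two $k$-bad sites more than $10K_0R_k$ apart. Otherwise call it $(k+1)$-good.

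By induction, $k$-goodness depends only on values within distance $3K_0R_k$. Independence bounds the probability of being $(k+1)$-bad by $CR_{k+1}^4R_k^{-40}\le R_{k+1}^{-20}$.

Suppose that $(\mathrm P_{k+1})$ fails at a $(k+1)$-good point $q$. Write $R,\delta,\gamma$ for the quantities with index $k+1$, and $\operatorname{diag}(a_1,a_2)=\mathbf A(\gamma,0)$. Put $R'=C_5R_k/\delta_k$ with $C_5$ large. All $k$-bad points of $B_{K_0R}(q)$ lie in a strip $|y-y_*|\le R'$, with $|y_*|\le K_0R$. Define
$$\varrho^2=(x+R')^2+\frac{a_1}{a_2}(y-y_*)^2,\qquad\psi=\varrho^{1/2}+\frac16(x+R')\varrho^{-1/2}.$$
Direct differentiation gives
$$a_1\psi_{xx}+a_2\psi_{yy}\ge\frac{a_1}8\varrho^{-3/2},\qquad\psi_x\ge\frac1{12}\varrho^{-1/2},\qquad|\nabla^i\psi|\le C\varrho^{\frac12-i}\quad(i\le2).$$

In (6.2) take $\varphi_s=M'\sigma\sqrt{R'}\,\psi$, with $M'$ universal. This choice is allowed, because $\sqrt{R'R}\le CR_k^{1.3}$ while $\delta R=R_k^{1.35}$.

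Since $|\nabla u_s-(\gamma,0)|\le C(M'\sigma+\delta)$ is small, we have $\mathbf A(\nabla u_s):D^2\psi\ge0$. Hence $\operatorname{div}Tu_s\ge\delta/R$, and Lemma 2.1 forces $P\in\Sigma$. On the wall,
$$\frac{\partial_xu_s}{\sqrt{1+(\partial_yu_s)^2}}\ge\gamma-C\delta+\frac{M'\sigma}{12}\sqrt{\frac{R'}\varrho}-C(M'\sigma)^2\frac{R'}\varrho\ge\gamma_k+cM'\sigma\sqrt{\frac{R'}\varrho},$$
provided $C_3$ is large and $\sigma$ is small. There are two cases.

- If $P$ is in the strip, then $\varrho\le CR'$. For large $M'$ we get $Tu_s\cdot e_1>\beta_0+\sigma\ge\beta^g$, contrary to Lemma 2.1.
- If $P$ is outside the strip, it is $k$-good. Since $|D^2u_s|\le C/R'$, condition (6.1) holds for large $C_5$. This contradicts $(\mathrm P_k)$.

This proves Proposition 6.1. ∎

## Appendix A

### A.1. Proof of Lemma 3.3

We use interior regularity in the following form. The boundary of $L(p)$ is smooth in $\Omega$, with mean curvature $O(1/N)$. For each $\alpha>0$ there is $\theta>0$ such that the following holds at a boundary point $P$ with first coordinate $x\le N/4$. In $B_{\theta x}(P)$, the set is a subgraph over its tangent plane, with slope at most $\alpha$ and derivatives of order $i=2,3$ bounded by $Cx^{1-i}$. This follows by compactness from De Giorgi's theorem, the absence of singular minimizing cones in $\mathbb R^3$ [23, Chapters 21 and 26–28], and Schauder estimates.

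**∘ The layer is thin.** Let $Z$ be the closure of $\{0<\chi<1\}$. On $Z$ we have
$$d\le5\min(x+r,\ell),\qquad|\nabla\chi|\le\frac C{x+r}.$$
Let $Z'$ be the set of points with $x\ge r/2$ that lie within $x/10$ of $Z$. For $P\in Z'$ with first coordinate $x$, and any ball $B\subset B_{x/2}(P)$,
$$|D\cap B|\le Cx^2\Psi(D\cap B)\le Cc_1x^3.\tag{A.1}$$
By Lemma 3.1, every point of $Z'\cap(D\cup\partial L_0\cup\partial L_1)$ is then within $Cc_1^{1/3}x$ of both boundaries.

Fix a small $\alpha$, and then take $c_1$ small. Near each $P\in Z'\cap\partial L_0$, in a ball $B$ of radius $cx$, the two sets are subgraphs of functions $f_0\le f_1$ over a common plane, with small slopes. The difference solves a linear uniformly elliptic equation, with coefficients controlled at scale $x$ and right side $O(1/N)$. The local maximum principle and interior estimates [19, Theorems 9.20 and 9.11] bound $f_1-f_0+x|\nabla(f_1-f_0)|$ on a smaller ball by $C(x^{-2}|D\cap B|+x^2/N)$.

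Consequently $\partial L_1$ is there the normal graph over $\partial L_0$ of a function $h\ge0$, and $D$ is the region between the two surfaces. On a smaller ball,
$$h+x|\nabla h|\le C\big(\Psi(D\cap B)+x^2/N\big).\tag{A.2}$$

**∘ Gluing away from the wall.** In $\{x\ge r\}$ define two sets $F_0,F_1$. Near $Z$, they are bounded by the normal graphs of $\chi h$ and $(1-\chi)h$ over $\partial L_0$, with $\chi$ evaluated at the base point. Away from $Z$, put $(F_0,F_1)=(L_0,L_1)$ where $\chi=0$, and $(F_0,F_1)=(L_1,L_0)$ where $\chi=1$. These definitions agree on their overlap, because $h\ll x$.

Let $\zeta(x)$ rise linearly from $0$ at $x=r$ to $1$ at $x=2r$. The area element of the normal graph of a function $f$, with $0\le f\le h$, weighted by $\zeta$, differs from that of $\partial L_0$ by at most
$$C\Big(|\nabla f|^2+\frac{f^2}{x^2}+\frac fN+\frac fr\mathbf 1_{x\le3r}\Big).$$
We compare the graphs of $\chi h$ and $(1-\chi)h$ with those of $0$ and $h$. At base points outside $Z$ the two pairs coincide.

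Cover $Z\cap\{x\ge r/2\}$ by balls with radii $cx_i$, where $x_i$ is the first coordinate of the center. Choose them so that the enlarged balls $B_i$ appearing in (A.2) have bounded overlap. There are at most $C\ell/x$ balls at each dyadic scale $x\le C\ell$, so $\sum x_i^2\le C\ell^2$. Thus $\omega_i=\Psi(D\cap B_i)+x_i^2/N$ satisfies $\sum\omega_i\le Cr$.

The area of $\partial L_0$ in the $i$th ball is at most $Cx_i^2$. By (A.2), this ball contributes an error at most $C(\omega_i^2+r\omega_i)$. Therefore
$$\sum_{i=0,1}\int\zeta\,d|D\mathbf 1_{F_i}|\le\sum_{i=0,1}\int\zeta\,d|D\mathbf 1_{L_i}|+Cr^2.\tag{A.3}$$

**∘ Gluing near the wall.** Define
$$u_0=(1-\zeta)(\mathbf 1_{L_0}+\chi\mathbf 1_D)+\zeta\mathbf 1_{F_0},\qquad u_1=(1-\zeta)(\mathbf 1_{L_1}-\chi\mathbf 1_D)+\zeta\mathbf 1_{F_1}.$$
These functions have the required traces. The expressions in parentheses are complementary convex combinations of $\mathbf 1_{L_0}$ and $\mathbf 1_{L_1}$.

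By the product rule and (A.3), it remains to bound the terms containing $(1-\zeta)\nabla\chi$ or $\nabla\zeta$. They have size at most $C/r$ and are supported in $D\cap\{d\le\min(Cr,10\ell)\}$. Their total is at most $Cr\Psi(D)\le Cr^2$. ∎

### A.2. Proof of Lemma 6.2

In this proof $\ell$ is a power of two comparable to $c_2(\sigma\Lambda\log(1/\sigma))^{-2}$, with $c_2$ small. In particular $\ell\le\sigma^{-2}$. Let $[h]$ be the $\frac12$-Hölder seminorm, and set
$$\|h\|=\ell^{-1/2}\sup|h|+[h],\qquad\|f\|_*=\sup_{|J|\le\ell}|J|^{-1/2}\Big|\int_Jf\Big|.$$

**∘ The linear problem.** Let $\vartheta$ be a smooth even cutoff, equal to one on $[-1,1]$ and supported in $[-2,2]$. Let $\Pi=\vartheta(\ell|\partial_y|)$. Given $f$, put
$$v=-\frac1{\sqrt{a_1a_2}}\,|\partial_y|^{-1}e^{-\sqrt{a_2/a_1}\,x|\partial_y|}(1-\Pi)f.$$
Then $a_1v_{xx}+a_2v_{yy}=0$ and $a_1v_x(0,\cdot)=f-\Pi f$.

Decompose $(1-\Pi)f$ into Littlewood–Paley pieces $f_k$ of wavelength $2^k<\ell$, $k\in\mathbb Z$, and let $v_k$ be the corresponding parts of $v$. Integration by parts against the convolution kernels gives
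$$|\Pi f|\le C\ell^{-1/2}\|f\|_*,\qquad|f_k|\le C2^{-k/2}\|f\|_*.$$
Also
$$|\nabla^iv_k|\le C2^{k(1-i)}e^{-cx/2^k}\sup|f_k|.\tag{A.4}$$
Summing, we get $\sup|v|\le C\sqrt\ell\,\|f\|_*$ and $\|v(0,\cdot)\|\le C\|f\|_*$.

**∘ Composition.** For $|h_1|\le1$ and $i=0,1$ we claim that
$$\|\partial_z^i\xi(\cdot,h_1)\,h_2\|_*\le C\Lambda\Big(\sup|h_2|+\sqrt\ell\log\ell\,\big([h_2]+[h_1]\sup|h_2|\big)\Big).\tag{A.5}$$
This is the dyadic argument for nonlinear Young integrals; compare [7].

Write $X=[h_2]+[h_1]\sup|h_2|$. Freeze $h_1$ and $h_2$ at the left endpoint of $J$. By (6.3), the resulting integral is at most $\Lambda|J|^{1/2}\sup|h_2|$.

Now bisect repeatedly, freezing the functions at the left endpoint of each piece. By (6.3) for $i$ and $i+1$, bisecting a piece $I$ changes its integral by at most $C\Lambda|I|X$. Each generation therefore contributes at most $C\Lambda|J|X$. After at most $\log_2\ell$ generations the pieces have length at most one, and the remaining error is at most $C|J|X$. Since $|J|\le\sqrt\ell\,|J|^{1/2}$, this proves (A.5).

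**∘ The fixed point.** Consider the map $h\mapsto v(0,\cdot)$ obtained from $f=\sigma\xi(\cdot,h)$, on the ball $\|h\|\le C_6\sigma\Lambda$. For small $c_2$ this ball lies in $\{|h|\le1\}$.

With $i=0$ and $h_2=1$, (A.5) gives $\|f\|_*\le C\sigma\Lambda$. Here $C$ is independent of $C_6$ once $c_2$ is small, so for large $C_6$ the ball is preserved. With $i=1$ and $h_2=h-h'$, integrating along the segment from $h'$ to $h$ gives
$$\|f-f'\|_*\le C\sigma\Lambda\sqrt\ell\log\ell\,\|h-h'\|.$$
The map is therefore a contraction for small $c_2$. Its fixed point depends continuously on $\xi$, since $\|f\|_*\le\sqrt\ell\sup|f|$. The corresponding $v$ satisfies $|v|\le1$, and the error in the boundary condition is
$$|\Pi f|\le C\sigma\Lambda\ell^{-1/2}\le C\sigma^2\log^2(1/\sigma).$$

By (A.4), the pieces with $k\ge0$ satisfy the stated derivative bounds. For $k<0$ we bootstrap. Since $h$ is bounded in $C^{1/2}$, the function $f$ has $C^{1/2}$ norm at most $C\sigma$. Then (A.4) bounds $h$ in $C^{3/2}$, so $f$ has $C^{3/2}$ norm at most $C\sigma$. Hence $|f_k|\le C\sigma2^{3k/2}$. The pieces with $k<0$ therefore sum in $C^2$, with derivatives bounded by $C\sigma e^{-cx}$. ∎
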